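# A free Brenier theorem for convex matrix models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider two unitarily invariant multi-matrix models with convex potentials. We prove that their quadratic Wasserstein distance converges to the Biane–Voiculescu distance between their limit laws. Their Brenier couplings converge to an optimal coupling $(x,y)$ with $\mathrm W^*(x)=\mathrm W^*(y)$. If one potential is strongly convex, this is the only optimal coupling. No smallness or smoothness is assumed. In particular, free monotone transport exists beyond the perturbative regime of Guionnet and Shlyakhtenko, Caffarelli's contraction theorem has a multivariable free analogue, and the limit of every convex model generates a free group factor.

## 1. Introduction

### 1.1 The problem and earlier work

Fix $m\ge1$. For $m$-tuples of self-adjoint elements of a tracial von Neumann algebra $(M,\tau)$ write
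$$\langle x,y\rangle=\sum_j\tau(x_jy_j),\qquad |x|^2=\langle x,x\rangle,\qquad q(x)=\tfrac12|x|^2,\qquad \|x\|=\max_j\|x_j\|.$$
We write $\tau(x)$ for the scalar tuple $(\tau(x_j))_j$. A *coupling* of two noncommutative laws $\mu,\nu$ is a pair $(x,y)$ in one algebra with these laws. Biane and Voiculescu [BV] defined $d(\mu,\nu)$ as the infimum of $|x-y|$ over couplings.

Suppose $\mu,\nu$ are limits of matrix models $\mu_N,\nu_N$ with densities proportional to $e^{-N^2V}$ and $e^{-N^2W}$. There are three basic questions.

1. Does the classical distance $W_2(\mu_N,\nu_N)$ converge to $d(\mu,\nu)$? See [GJNS, §6.1] and [BB, §4].
2. Do the Brenier maps have a large-$N$ limit? See [J2, §1].
3. Is the optimal coupling of $\mu$ and $\nu$ unique and given by a map, as in Brenier's theorem?

For $m\ge2$, the best positive result is due to Guionnet and Shlyakhtenko [GS2]. For $V=q$ and $W$ a sufficiently small analytic perturbation of $q$, they construct a free monotone transport and show that it approximates the Brenier maps in $L^2$. By duality [JLS, GJNS], Question 1 has a positive answer whenever the matrix transport potentials converge to a sufficiently smooth convex limit. This route is described in [J3, §1.1] for a Gaussian source and a convex target. To my knowledge, the required potential has been constructed only perturbatively.

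Transport maps for larger classes of potentials are built in [DGS, J2, JLS, JNP]. They come from diffusions and are not claimed to be optimal. These works assume strong convexity and at least a locally Lipschitz gradient, as do the results on convergence of moments in [GS1, J1].

For general invariant ensembles, the answer to Question 1 is negative: see [GJNS, Prop. 6.2], [J3, §4.4] and [J4].

### 1.2 Setting

Throughout, tuples lie in algebras from a fixed class $\mathfrak A$. The main case is the class of **all** tracial von Neumann algebras. The proofs also apply word for word to the class of Connes-embeddable algebras, with $d$ defined by embeddable couplings.

A *tracial function* is a real function of the law of a tuple. It is defined either on all tuples or on those with $\|x\|\le r$. Adapting [GJNS], we call it *E-convex* if it is convex in each algebra and $u(E_Bx)\le u(x)$ for every trace-preserving conditional expectation $E_B$.

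Let $\mathbb H_N=M_N(\mathbb C)^m_{sa}$, with the Euclidean structure given by the normalized trace. Let $D_r=\{x\in\mathbb H_N:\|x\|\le r\}$. For functions $u_N$ on $\mathbb H_N$ or on $D_r$, and a tracial function $u_\infty$, write $u_N\to u_\infty$ if
$$u_{N_k}(x_k)\to u_\infty(x)$$
whenever $N_k\to\infty$ and the points $x_k$ of the domain are bounded in operator norm and converge in law to $x$. This is a sequential form of Jekel's *asymptotic approximability by trace polynomials* [J1].

Random tuples are said to *converge* to a law if the normalized trace of every polynomial converges in probability.

**Definition.** A *convex model* is a sequence of probability measures
$$d\mu_N\propto e^{-N^2V_N}1_{D_r}\,dx,\qquad 0<r<\infty,$$
such that:

* $V_N$ is continuous, convex and invariant under unitary conjugation;
* $V_N\to V_\infty$ for some E-convex $V_\infty$;
* for $X_N\sim\mu_N$, the vector $\tau(X_N)\in\mathbb R^m$ converges in probability to a constant.

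The model is *$c$-strongly convex*, for $c>0$, if $V_N-cq$ is convex and $V_\infty-cq$ is E-convex.

The third condition is necessary for a limit law to exist. It is automatic in the strongly convex case (Corollary 3.5). In that case we also allow $r=\infty$, meaning no cutoff.

**Examples.** One may take $V_N=V$ for any tracial function $V$ that is convex in every tracial algebra and continuous in law on norm balls. Such a $V$ is E-convex. Indeed, the averages of copies of $x$ that are free with amalgamation over $B$ converge in $L^2$, and hence in law, to $E_Bx$.

This covers $cq+\sum_k\tau(v_k(\ell_k(x)))$ for arbitrary convex $v_k:\mathbb R\to\mathbb R$ and real linear forms $\ell_k$. In particular it covers such quartic interactions at any coupling strength. The uniform measure on $D_r$ is a convex model that is not strongly convex. When $\mathfrak A$ is the embeddable class, one may use any trace polynomial that is convex on matrices, because its gradient at $x$ lies in $\mathrm W^*(x)$.

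### 1.3 Results

**Theorem A.** *Let $(\mu_N)$ and $(\nu_N)$ be convex models. Let $T_N$ be the Brenier map from $\mu_N$ to $\nu_N$, and let $X_N\sim\mu_N$.*

1. *The models converge to laws $\mu$ and $\nu$, and $W_2(\mu_N,\nu_N)\to d(\mu,\nu)$.*
2. *The pair $(X_N,T_N(X_N))$ converges to an optimal coupling $(x,y)$ of $\mu$ and $\nu$, and $\mathrm W^*(x)=\mathrm W^*(y)$. For each $\eta>0$ there is a tuple $p$ of noncommutative polynomials with*
$$\limsup_N\mathbb E\,|T_N(X_N)-p(X_N)|^2<\eta,$$
*and likewise for $T_N^{-1}$.*
3. *If one of the models is strongly convex, then the optimal coupling is unique up to joint law. Moreover, every sequence of couplings of $\mu_N,\nu_N$ whose cost tends to $d(\mu,\nu)^2$ converges to it.*

**Corollary B.** *Let $\nu$ be the limit of a convex model and $s$ a standard free semicircular $m$-tuple. There is a tuple $y$ with law $\nu$, optimally coupled to $s$, such that $\mathrm W^*(y)=\mathrm W^*(s)\cong L(\mathbb F_m)$.*

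*If the model is $c$-strongly convex, then $y=\nabla\varphi(s)$ for an E-convex tracial function $\varphi$, defined on all tuples, such that $c^{-1/2}q-\varphi$ is convex. Thus $\nabla\varphi$ is $c^{-1/2}$-Lipschitz in $L^2$.*

The convergence of maps is in $L^2$, as in [GS2]. We do not claim uniform convergence on norm balls or a C\*-isomorphism. Nor do we claim uniqueness when neither model is strongly convex.

### 1.4 Method

The key idea is from [J1]. To show that an object has a tracial limit, approximate it, with dimension-free error, by finitely many operations that preserve tracial limits. There the operations are Gaussian convolution and inf-convolution, and the application is to free entropy.

We apply this idea to Kantorovich potentials. A step of Sinkhorn's algorithm is a logarithmic Laplace transform, which can be built from those two operations (§3). A number of steps independent of $N$ yields almost optimal potentials (§5). Their limits satisfy Fenchel's inequality in every algebra, so they control all free couplings (§6). Strong convexity is removed by a stability estimate for Brenier maps that uses unitary invariance (§4).

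All cutoffs are finite until §7.

## 2. Standard facts

Normalize Lebesgue measure on $\mathbb H_N$ so that $e^{-N^2q}dx$ is a probability measure. It is the law of a GUE tuple $S$, and $\mathbb E|S|^2=m$. The law $\gamma_t$ of $\sqrt t\,S$ has density $t^{-mN^2/2}e^{-N^2q/t}$. Put
$$\mathsf H(\rho|\sigma)=N^{-2}\int\log\frac{d\rho}{d\sigma}\,d\rho,\qquad \mathsf h(\rho)=-N^{-2}\int\log\frac{d\rho}{dx}\,d\rho .$$

**(F1)** Suppose $\sigma\propto e^{-N^2U}dx$, where $U-cq$ is convex and may take the value $+\infty$. Then the Poincaré, Talagrand and logarithmic Sobolev inequalities hold [BGL]:
$$\operatorname{Var}_\sigma f\le\frac1{cN^2}\int|\nabla f|^2d\sigma,\qquad \frac c2W_2(\rho,\sigma)^2\le \mathsf H(\rho|\sigma)\le\frac1{2c}\int\Big|N^{-2}\nabla\log\frac{d\rho}{d\sigma}\Big|^2d\rho .$$

**(F2)** Almost surely $\|S\|\le3$ for large $N$. If deterministic norm-bounded tuples $x_N$ converge in law to $x$, then $(x_N,S)$ converges almost surely in law to $(x,s)$, where $s$ is semicircular and free from $x$ [AGZ].

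**(F3)** For compactly supported $\rho$, the entropy of $\rho_t=\rho*\gamma_t$ is nondecreasing in $t\ge0$. For $0<s<t$,
$$W_2(\rho_s,\rho_t)^2\le\tfrac12(t-s)\big(\mathsf h(\rho_t)-\mathsf h(\rho_s)\big).$$
This is the Benamou–Brenier bound [AGS, Ch. 8] for the velocity $v_t=-\nabla\log\rho_t/(2N^2)$, combined with de Bruijn's identity $\frac d{dt}\mathsf h(\rho_t)=2\int|v_t|^2d\rho_t$.

**(F4)** Let $\varphi$ be convex on an open convex set carrying a probability density $\rho$, and let $A$ be its Alexandrov Hessian. Then $\rho'=(\nabla\varphi)_\#\rho$ has a density if and only if $\det A>0$ $\rho$-a.e. In that case $\rho'(\nabla\varphi)\det A=\rho$ holds $\rho$-a.e. See [M, §4] and [AGS, §5.5].

We record two elementary consequences of the definitions. First, suppose $u_N\to u_\infty$ and each $u_N$ is continuous. Compactness of the space of laws bounded by $r$ gives $\sup_N\sup_{D_r}|u_N|<\infty$. If random tuples $X_N\in D_r$ converge to $\mu$, then passing to almost surely convergent subsequences gives
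$$\mathbb E\,u_N(X_N)\to u_\infty(\mu).\tag{2.1}$$

Second, every probability measure $\rho$ of finite second moment and every convex model satisfy
$$\mathsf h(\rho)\le\int q\,d\rho,\qquad\qquad \inf_N\mathsf h(\mu_N)>-\infty.\tag{2.2}$$
The first inequality is $\mathsf H(\rho|\gamma_1)\ge0$. For the second, use $\mathsf h(\mu_N)\ge-2\sup|V_N|+N^{-2}\log\operatorname{vol}D_r$ and $\operatorname{vol}D_r\ge(r/3)^{mN^2}\gamma_1(D_3)$.

## 3. Laplace transforms preserve convex tracial limits

This section extends the scheme of [J1, §6]. Related Laplace principles appear in [D, GJNP]. We need to allow nonsmooth functions with a cutoff, and to track convexity of the limit in every algebra of $\mathfrak A$.

Let $\mathcal C_r(a)$ be the class of families $u=(u_N)_{N\le\infty}$ on the balls of radius $r$ such that $u_N\to u_\infty$, each $u_N-aq$ with $N<\infty$ is continuous and convex, and $u_\infty-aq$ is E-convex.

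For real $a\le b$, let $\mathcal S(a,b)$ be the class of everywhere defined families $u=(u_N)_{N\le\infty}$ such that:

* **(S1)** $u_N\to u_\infty$.
* **(S2)** $u_N-aq$ and $bq-u_N$ are convex for all $N\le\infty$.
* **(S3)** $\frac d{dt}\big|_{t=0}u_\infty(x+th)=0$ whenever $x\in B^m_{sa}$ and $E_Bh=0$.
* **(S4)** For some $\kappa\in\mathbb R$, $\ \sup_{N<\infty}\sup_x\|\nabla u_N(x)-\kappa x\|<\infty$.

The derivatives exist by (S2). If $a\ge0$, then (S3) is equivalent to E-convexity of $u_\infty$, and monotonicity of the gradient forces $\kappa\ge0$.

Sums, real multiples and dilations act on these classes with the obvious change of $(a,b)$. We have $q\in\mathcal S(1,1)$, and convergent sequences of constants lie in $\mathcal S(0,0)$. Restriction maps $\mathcal S(a,b)$ into $\mathcal C_r(a)$.

Extend functions in $\mathcal C_r(a)$ by $+\infty$. For finite $N$ and $t>0$ define
$$P_tu(x)=\mathbb E\,u(x+\sqrt tS),\qquad Q_tu(x)=\inf_y\Big[u(y)+\frac{q(x-y)}t\Big],$$
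$$R_tu(x)=-N^{-2}\log\mathbb E\,e^{-N^2u(x+\sqrt tS)}.$$
For $N=\infty$ put $P_tu_\infty(x)=u_\infty(x+\sqrt t s)$, with $s$ semicircular and free from $x$. Define $Q_tu_\infty(x)$ by the same infimum as above, over $y$ in any algebra containing $x$.

If $u_\infty$ is E-convex, replacing $y$ by $E_{\mathrm W^*(x)}y$ does not increase the bracket. Hence **this infimum does not depend on the ambient algebra**, and $Q_tu_\infty$ is a tracial function. It is finite because the bracket is at least $u_\infty(\tau(y))+q(\tau(x)-\tau(y))/t$.

**Lemma 3.1.** *$P_t$ preserves $\mathcal S(0,b)$. The operator $Q_t$ maps $\mathcal S(0,b)$ into $\mathcal S(0,b/(1+bt))$, and $\mathcal C_r(0)$ into $\mathcal S(0,1/t)$.*

*Proof.* For $P_t$, properties (S2) and (S4) are immediate. Property (S1) follows from (F2), with uniform integrability supplied by a bound $|u_N(x)|\le K(1+|x|^2)$ independent of $N$. For E-convexity, note that the expectation from $M*\mathrm W^*(s)$ onto $B*\mathrm W^*(s)$ sends $x+\sqrt ts$ to $E_Bx+\sqrt ts$.

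Now consider $Q_t$. The bracket is jointly convex in $(x,y)$. For $N=\infty$ it does not increase when $E_B$ is applied to both variables. This gives convexity and E-convexity.

For the upper bound in (S2), let $x=(1-\theta)x_0+\theta x_1$. Given a competitor $y$ at $x$, use $y+\beta(x_i-x)$ at $x_i$. This gives
$$(1-\theta)Q_tu(x_0)+\theta Q_tu(x_1)-Q_tu(x)\le\Big(b\beta^2+\frac{(1-\beta)^2}t\Big)\theta(1-\theta)\,q(x_1-x_0).$$
Take $\beta=1/(1+bt)$ in the smooth case. In the cutoff case take $\beta=0$, so that the term $b\beta^2$ is absent.

For finite $N$, the minimizer $y$ satisfies $\nabla Q_tu_N(x)=(x-y)/t$. In the cutoff case $\|y\|\le r$, which gives (S4). In the smooth case $(x-y)/t=\nabla u_N(y)=\kappa y+e$ with $\|e\|$ uniformly bounded. Therefore
$$y=\frac{x-te}{1+t\kappa},\qquad \frac{x-y}t=\frac{\kappa x+e}{1+t\kappa},\tag{3.1}$$
which gives (S4). In both cases the minimizers stay bounded in norm when $x$ does.

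It remains to prove (S1). Let norm-bounded $x_k$ converge in law to $x$, and let $y_k$ be the minimizers. Every subsequence has a further subsequence along which $(x_k,y_k)$ converges in law. The limit supplies a competitor in an algebra containing a copy of $x$. Hence $\liminf Q_tu_{N_k}(x_k)\ge Q_tu_\infty(x)$.

Conversely, let $y\in\mathrm W^*(x)^m_{sa}$ be a competitor. Approximate $y$ in $L^2$ by self-adjoint polynomials in $x$, and truncate their spectra to $[-\|y\|,\|y\|]$. Evaluate these functions at $x_k$ and use a diagonal argument. We obtain $y_k$ with $\|y_k\|\le\|y\|$ and $(x_k,y_k)\to(x,y)$ in law. Using these competitors gives $\limsup Q_tu_{N_k}(x_k)\le Q_tu_\infty(x)$. ∎

The next lemma is a variant of the Trotter formula of [J1], with an error that is uniform on the whole space.

**Lemma 3.2.** *If $v$ and $bq-v$ are convex on $\mathbb H_N$, then*
$$0\le(Q_{t/k}P_{t/k})^kv-R_tv\le \frac{mb^2t^2}{2k}.$$

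*Proof.* Put $\delta=t/k$ and $Z=\sqrt\delta S$. Let $y$ be the minimizer in $Q_\delta P_\delta v(x)$. Then $p:=(x-y)/\delta=\mathbb E\nabla v(y+Z)$. Set $F(z)=v(y+z)-\langle p,z\rangle$. Translating the Gaussian density gives
$$R_\delta v(x)=\frac{q(x-y)}\delta-N^{-2}\log\mathbb Ee^{-N^2F(Z)},$$
while $Q_\delta P_\delta v(x)=q(x-y)/\delta+\mathbb EF(Z)$.

The difference $Q_\delta P_\delta v(x)-R_\delta v(x)$ thus equals $\mathsf H(\gamma_\delta|\sigma)\ge0$, where $\sigma\propto e^{-N^2F}\gamma_\delta$. Since $F$ is convex, (F1) bounds it by
$$\frac\delta2\,\mathbb E|\nabla v(y+Z)-p|^2\le\frac\delta2\,\mathbb E|\nabla v(y+Z)-\nabla v(y)|^2\le\frac{mb^2\delta^2}2 .$$
The operator $Q_\delta P_\delta$ preserves the hypothesis on $v$. The semigroup $R_t$ preserves order and commutes with adding constants. So the $k$ errors add. ∎

**Lemma 3.3.** *$R_t$ maps $\mathcal S(0,b)$ into $\mathcal S(0,b/(1+bt))$, and $\mathcal C_r(0)$ into $\mathcal S(0,1/t)$. That is, the sequence $(R_tu_N)$ has a limit function with which it belongs to the stated class.*

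*Proof.* We first prove a closure property. Suppose $(v_N)_{N<\infty}$ satisfies (S4), and satisfies (S2) with constants $(0,b')$. Suppose $u^j\in\mathcal S(0,b')$ and
$$\lim_j\limsup_N\sup_{D_{r'}}|u^j_N-v_N|=0\quad\text{for every }r'.\tag{3.2}$$
If $x$ is a limit in law of norm-bounded matrix tuples $x_k$, then $u_\infty^j(x)$ is Cauchy in $j$, and $v_{N_k}(x_k)$ converges to its limit. This applies in particular to scalar $x$. For arbitrary $x$, (S2) and (S3) give
$$0\le u^j_\infty(x)-u^j_\infty(\tau(x))\le b'q(x-\tau(x)).$$
So $u^j_\infty$ is pointwise bounded in $j$. Let $v_\infty$ be its limit along a free ultrafilter. Convexity inequalities and E-convexity pass to this limit, so $v\in\mathcal S(0,b')$.

Next we check (S4) for $R_tu_N$. Let $Y$ have density proportional to $\exp(-N^2[u_N(y)+q(x-y)/t])$. Then $\nabla R_tu_N(x)=(x-\mathbb EY)/t$. In the cutoff case $\|\mathbb EY\|\le r$. In the smooth case this gradient also equals $\mathbb E\nabla u_N(Y)=\kappa\mathbb EY+e$ with $\|e\|$ uniformly bounded, and (3.1) applies.

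The smooth case now follows from Lemmas 3.1 and 3.2 and the closure property.

Let $u\in\mathcal C_r(0)$, with $|u_N|\le K$ on $D_r$. By the smooth case, $R_tQ_su\in\mathcal S(0,1/t)$ for every $s>0$. For fixed $N$ we have $Q_su_N\uparrow u_N$ as $s\downarrow0$. Hence $R_tQ_su_N\uparrow R_tu_N$, and $R_tu_N$ satisfies (S2). It remains to prove (3.2) for these approximants.

Take $0<\eta<1/2$ and $s=(\eta r/3)^2$. For $y\in\mathbb H_N$, let $p\in D_r$ be the minimizer in $Q_su_N(y)$. By convexity, $u_N\le u_N(p)+2K\eta$ on $(1-\eta)p+\eta D_r$. A symmetric set $A$ satisfies $\gamma_s(A+z)\ge e^{-N^2q(z)/s}\gamma_s(A)$, since $\cosh\ge1$. Apply this with $A=\eta D_r$ and $z=(1-\eta)(p-y)$:
$$\mathbb E\,e^{-N^2u_N((1-\eta)y+\sqrt sS)}\ge\gamma_1(D_3)\,e^{-2K\eta N^2}e^{-N^2Q_su_N(y)}.$$
Substitute $y=x+\sqrt tS'$ with an independent GUE tuple $S'$, and average. With $t'=(1-\eta)^2t+s$, we get
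$$R_{t'}u_N((1-\eta)x)\le R_tQ_su_N(x)+2K\eta-N^{-2}\log\gamma_1(D_3).$$
For $x\in D_{r'}$, compare the Gaussian densities with mean and variance parameters $((1-\eta)x,t')$ and $(x,t)$. On $D_r$ their logarithms differ by at most $K'\eta N^2$, where $K'$ depends only on $m,r,r',t$. Therefore
$$0\le R_tu_N-R_tQ_su_N\le(2K+K')\eta+o(1)\quad\text{uniformly on }D_{r'}.$$
Letting $\eta\to0$ proves (3.2). ∎

Define the logarithmic Laplace transform and the Legendre transform by
$$\Lambda_\varepsilon u(x)=\frac\varepsilon{N^2}\log\int e^{N^2(\langle x,y\rangle-u(y))/\varepsilon}dy,\qquad u^*(x)=\sup_y\,[\langle x,y\rangle-u(y)].$$

**Proposition 3.4.** *Let $0<a\le b$ and $\varepsilon>0$. Then $\Lambda_\varepsilon$ maps $\mathcal S(a,b)$ into $\mathcal S(1/b,1/a)$, and $\mathcal C_r(a)$ into $\mathcal S(0,1/a)$. If $u\in\mathcal S(a,b)$, then $u^*\in\mathcal S(1/b,1/a)$, and*
$$u_\infty(x)+u_\infty^*(y)\ge\langle x,y\rangle\quad\text{in every algebra of }\mathfrak A.\tag{3.3}$$

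*Proof.* Since $\Lambda_\varepsilon u(x)=\varepsilon\Lambda_1(u/\varepsilon)(x/\varepsilon)$, we may take $\varepsilon=1$. Write $u=aq+v$. Completing the square gives
$$\Lambda_1u(x)=\frac{q(x)}a-R_{1/a}v\Big(\frac xa\Big)-\frac m2\log a,\qquad u^*(x)=\frac{q(x)}a-Q_{1/a}v\Big(\frac xa\Big).$$
The second identity also holds for $N=\infty$, with the supremum taken in any algebra containing $x$. This gives (3.3).

Now apply Lemmas 3.1 and 3.3. In the smooth case $v\in\mathcal S(0,b-a)$, so the subtracted functions of $x$ lie in $\mathcal S(0,1/a-1/b)$. In the cutoff case $R_{1/a}v(\cdot/a)\in\mathcal S(0,1/a)$. ∎

In particular, for $V\in\mathcal C_r(c)$ with $c>0$, the normalized log partition function $\Lambda_1V_N(0)$ converges. We may therefore normalize $V$, within its class, so that $e^{-N^2V_N}$ is a probability density.

**Corollary 3.5.** *If $V\in\mathcal C_r(c)$ with $c>0$, then $X_N\sim\mu_N\propto e^{-N^2V_N}dx$ converges to a law.*

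*Proof.* Let $p$ be a self-adjoint polynomial. On the ball of radius $r$, the gradient and Hessian of $\tau(p)$ are bounded independently of the algebra, and the gradient at $x$ is a polynomial in $x$. Hence $V+t\tau(p)\in\mathcal C_r(c/2)$ for small $|t|$.

So $F_N(t)=\Lambda_1(V_N+t\tau(p))(0)$ converges for these $t$. By the Poincaré inequality, $F_N''(t)=N^2\operatorname{Var}_t\tau(p)$ is uniformly bounded. Hence $F_N'(0)=-\mathbb E\,\tau(p(X_N))$ converges. The variance of $\tau(p(X_N))$ is $O(N^{-2})$. ∎

## 4. Stability of invariant Brenier maps

The first half of the next proof is convexity of entropy along generalized geodesics [M; AGS, Ch. 9], with the remainder kept. The second half is a matrix version of the commutator argument behind Voiculescu's free Poincaré inequality.

**Lemma 4.1.** *Fix $N$. Let $\mu_N,\nu_N,\nu'_N$ be invariant probability measures, each supported on a ball $D_{r_i}\subset D_r$ and having a continuous positive density there. Suppose that $\nu_N$ is log-concave and has the same support as $\nu_N'$. Let $T,T'$ be the Brenier maps from $\mu_N$ to $\nu_N,\nu_N'$, and put $F=T-T'$. Then for every $t>0$,*
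$$\int|F-\tau(F)|^2d\mu_N\le8mr^2t^2\,\mathsf H(\nu_N'|\nu_N)+16mr^2\,\frac{m\log2+mr^2/2-\mathsf h(\mu_N)}{\log(1+t)}.$$

*Proof.* Let $A,A'$ be the Alexandrov derivatives of $T,T'$. By (F4) they are positive definite operators on $\mathbb H_N$ almost everywhere. Put
$$\bar A=\tfrac12(A+A'),\qquad\Theta=\tfrac12\bar A^{-1/2}(A-A')\bar A^{-1/2}.$$
Then
$$\log\det\bar A-\tfrac12\log\det A-\tfrac12\log\det A'=-\tfrac12\log\det(1-\Theta^2)\ge\tfrac12\|\Theta\|_{HS}^2 .$$

Let $\bar\nu$ be the image of $\mu_N$ under $\bar T=(T+T')/2$, which is the gradient of a convex function. Write $\nu_N=e^{-N^2W}dx$, so that $\mathsf H(\rho|\nu_N)=\int W\,d\rho-\mathsf h(\rho)$. By (F4),
$$\mathsf h(\bar\nu)=\mathsf h(\mu_N)+N^{-2}\int\log\det\bar A\,d\mu_N,$$
and similarly for $\nu_N$ and $\nu_N'$. These entropies are finite, by (2.2) and the determinant inequality above. Convexity of $W$ gives
$$0\le\mathsf H(\bar\nu|\nu_N)\le\tfrac12\mathsf H(\nu_N'|\nu_N)-\tfrac12N^{-2}\int\|\Theta\|^2_{HS}\,d\mu_N.\tag{4.1}$$
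The map $(\mathrm{id}+\bar T)/2$ takes values in $D_r$. Applying (F4) and (2.2) to it gives
$$N^{-2}\int\operatorname{Tr}\log(1+\bar A)\,d\mu_N\le m\log2+mr^2/2-\mathsf h(\mu_N).\tag{4.2}$$

For $z\in\mathbb H_N$ define $\partial_z:M_N(\mathbb C)_{sa}\to\mathbb H_N$ by $\partial_za=(i[a,z_j])_j$. Its operator norm is at most $2\sqrt m\|z\|$. Diagonalizing each $z_j$ shows that
$$\|\partial_z\|_{HS}^2=2N^2|z-\tau(z)|^2.$$

By uniqueness of Brenier maps, their convex potentials are unitarily invariant on the interior of the support of $\mu_N$. Thus $T(uxu^*)=uT(x)u^*$ for every unitary $u$ and every point $x$ where the potential is differentiable. The same holds for $T'$. Differentiate in $u$ at a point where both Alexandrov derivatives exist:
$$\partial_{F(x)}=(A-A')\partial_x=2\bar A^{1/2}\Theta\bar A^{1/2}\partial_x.$$

Let $\Pi$ be the spectral projection of $\bar A$ for $(t,\infty)$. Its rank $k$ is at most $\operatorname{Tr}\log(1+\bar A)/\log(1+t)$. Consider the subspace of those $a$ with
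$$\Pi\partial_xa=0\quad\text{and}\quad\Pi\Theta\bar A^{1/2}\partial_xa=0.$$
It has codimension at most $2k$. On it, both factors $\bar A^{1/2}$ may be replaced by $(1-\Pi)\bar A^{1/2}$, which has norm at most $\sqrt t$. On its orthogonal complement we use $\|F(x)\|\le2r$. This yields
$$2N^2|F(x)-\tau(F(x))|^2\le16mr^2t^2\|\Theta\|_{HS}^2+32mr^2k .$$
Integrate and use (4.1) and (4.2). ∎

**Corollary 4.2.** *Let $(\nu_N)$ be a convex model. There are strongly convex models $(\nu_N^\eta)$, $\eta>0$, with the same cutoff and the following property. For every convex model $(\mu_N)$, the Brenier maps $T_N,T_N^\eta$ from $\mu_N$ to $\nu_N,\nu_N^\eta$ satisfy*
$$\lim_{\eta\to0}\limsup_N\int|T_N-T_N^\eta|^2d\mu_N=0.\tag{4.3}$$
*In particular $\lim_\eta\limsup_NW_2(\nu_N,\nu_N^\eta)=0$, and $(\nu_N)$ converges to a law.*

*Proof.* Let $\beta$ be the limit of $\tau(y)$ under $\nu_N$. Put $\Delta(y)=\eta q(y)+q(\tau(y)-\beta)$ and $\nu_N^\eta\propto e^{-N^2\Delta}\nu_N$. This is an $\eta$-strongly convex model. By Jensen's inequality,
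$$\mathsf H(\nu_N^\eta|\nu_N)+\int\Delta\,d\nu_N^\eta=-N^{-2}\log\int e^{-N^2\Delta}d\nu_N\le\int\Delta\,d\nu_N\le\frac{\eta mr^2}2+o(1).$$
Both terms on the left are nonnegative.

The bound on the second term, with the definition of $\beta$, gives $\limsup_N\int|\tau(T_N-T^\eta_N)|^2d\mu_N=O(\eta)$. The bound on the first term controls the centered part of $T_N-T_N^\eta$, by Lemma 4.1 with $t=\eta^{-1/4}$ and (2.2). This proves (4.3).

Traces of polynomials are Lipschitz on $D_r$, uniformly in $N$. So convergence of $(\nu_N)$ follows from Corollary 3.5. ∎

## 5. Almost optimal potentials from Sinkhorn's algorithm

Let $C(\mu_N,\nu_N)$ be the maximum of $\mathbb E\langle X,Y\rangle$ over classical couplings. Fix a free ultrafilter $\omega$ on $\mathbb N$.

The next proof uses two classical ideas. One is the telescoping of entropy along Sinkhorn's algorithm (see [L]). The other is the propagation of Hessian bounds in the entropic proofs of Caffarelli's theorem [FGP, CP].

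**Proposition 5.1.** *Let $\sigma_N=e^{-N^2U_N}dx$ and $\nu_N=e^{-N^2W_N}dy$ be probability measures, with $U\in\mathcal S(a,b)$, $W\in\mathcal C_r(c)$ and $a,c>0$. Put $\ell=\sqrt{b/c}$. Let $\mu_N$ be probability measures of finite second moment with $w=\lim_\omega W_2(\mu_N,\sigma_N)<\infty$.*

*For each $\eta>0$ there are $a'>0$ and $f\in\mathcal S(a',\ell+\eta)$ such that*
$$\Gamma(f):=\lim_\omega\Big[\int f_N\,d\mu_N+\int f_N^*\,d\nu_N-C(\mu_N,\nu_N)\Big]\le\frac{\ell w^2}2+\eta .$$

*Proof.* We omit the index $N$. Fix $\varepsilon>0$ and put $L=\ell+\varepsilon b$. Starting from $\varphi_0=0$, define
$$\psi_k=\Lambda_\varepsilon(\varphi_k+\varepsilon U),\qquad\varphi_{k+1}=\Lambda_\varepsilon(\psi_k+\varepsilon W).$$

*Step 1: every $\varphi_k$ lies in $\mathcal S(0,\ell)$.* Suppose this holds for $k$. Then $\varphi_k+\varepsilon U\in\mathcal S(\varepsilon a,L)$. By Proposition 3.4, $\psi_k\in\mathcal S(1/L,1/(\varepsilon a))$, so $\psi_k+\varepsilon W\in\mathcal C_r(1/L+\varepsilon c)$. Now
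$$\frac1\ell-\frac1L=\frac{\varepsilon b}{\ell L}\le\frac{\varepsilon b}{\ell^2}=\varepsilon c .$$
Thus $\psi_k+\varepsilon W\in\mathcal C_r(1/\ell)$, and Proposition 3.4 gives $\varphi_{k+1}\in\mathcal S(0,\ell)$.

*Step 2: the number of iterations needed is independent of $N$.* Put
$$\pi(\varphi,\psi)=e^{N^2(\langle x,y\rangle-\varphi(x)-\psi(y))/\varepsilon}\,\sigma\otimes\nu,\qquad J(\varphi,\psi)=\int\varphi\,d\sigma+\int\psi\,d\nu .$$
By construction, $\pi_k=\pi(\varphi_k,\psi_k)$ has second marginal $\nu$, and $\pi_k'=\pi(\varphi_{k+1},\psi_k)$ has first marginal $\sigma$. Let $\rho_k$ be the first marginal of $\pi_k$. Then
$$J(\varphi_k,\psi_k)-J(\varphi_{k+1},\psi_k)=\varepsilon\mathsf H(\pi_k'|\pi_k)\ge0,$$
$$J(\varphi_{k+1},\psi_k)-J(\varphi_{k+1},\psi_{k+1})=\varepsilon\mathsf H(\pi_{k+1}|\pi_k')\ge\varepsilon\mathsf H(\rho_{k+1}|\sigma).$$

The initial value $\int\psi_0\,d\nu$ is bounded uniformly in $N$, since $\psi_0$ is uniformly bounded on $D_r$. As $\pi_k$ has mass one, Jensen's inequality gives $J(\varphi_k,\psi_k)\ge\langle\int x\,d\sigma,\int y\,d\nu\rangle$. This is bounded below uniformly in $N$. Indeed, $\nu$ is supported in $D_r$, and integration by parts gives
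$$a\int|x|^2d\sigma\le\int\langle\nabla U(x)-\nabla U(0),x\rangle\,d\sigma\le m+|\nabla U(0)|\int|x|\,d\sigma .$$
Hence $\sum_{k\ge1}\mathsf H(\rho_k|\sigma)\le K_\varepsilon$, with $K_\varepsilon$ independent of $N$. By Talagrand's inequality, for each $n$ there is $k\le n$ with
$$\lim_\omega W_2(\rho_k,\sigma)^2\le\frac{2K_\varepsilon}{an}.$$

*Step 3: the duality gap.* For this $k$ let $f=\varphi_k+\varepsilon U\in\mathcal S(\varepsilon a,L)$, and put
$$G(x,y)=f(x)+f^*(y)-\langle x,y\rangle\ge0 .$$
Let $(X,Y)\sim\pi_k$. Given $Y=y$, the density of $X$ is proportional to $e^{-N^2G(x,y)/\varepsilon}$. The function $G(\cdot,y)$ is convex and vanishes at its minimizer $x_y$. Integration by parts in dimension $mN^2$ gives
$$\mathbb E\,G(X,Y)\le\mathbb E\langle\nabla_xG(X,Y),X-x_Y\rangle=\varepsilon m .$$

Since $G\ge0$ and $\nabla_xG$ is $L$-Lipschitz in $x$, we have $|\nabla_xG|^2\le2LG$. So $\sqrt G$ is $\sqrt{L/2}$-Lipschitz in $x$. Choose $X'\sim\mu_N$ optimally coupled to $X$. Then $(X',Y)$ couples $\mu_N$ and $\nu_N$, and
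$$\Gamma(f)\le\lim_\omega\mathbb E\,G(X',Y)\le\Big(\sqrt{\varepsilon m}+\sqrt{L/2}\,\big(w+\sqrt{2K_\varepsilon/(an)}\big)\Big)^2 .$$
Choose $\varepsilon$ small and then $n$ large. ∎

## 6. Proof of Theorem A for models with cutoff

The limit laws $\mu$ and $\nu$ exist by Corollary 4.2.

### 6.1 A strongly convex target

Assume that $(\nu_N)$ is $c$-strongly convex. We prove parts (1) and (3), and that the optimal coupling satisfies $y\in\mathrm W^*(x)^m$.

*Step 1: there are $f^j\in\mathcal S(a_j,L_j)$ with $a_j>0$, $L_j\ge1$ and*
$$L_j\,\Gamma(f^j)\to0.\tag{6.1}$$

Put $g(t)=\lim_\omega\mathsf h(\mu_N*\gamma_t)$ and $w_t=\lim_\omega W_2(\mu_N,\mu_N*\gamma_t)$. By (F3) and (2.2), $g$ is finite, nondecreasing and bounded below. For $0<s<t$,
$$w_t\le\sqrt{ms}+\sqrt{t\,(g(t)-g(s))/2}.$$
Letting $s\to0$ gives $w_t^2\le t\,(g(t)-g(0+))/2$. Thus $w_t^2=o(t)$ as $t\to0$.

Fix a small $\delta>0$. By Corollary 4.2 there is a strongly convex model $(\mu_N')$ with $\limsup_NW_2(\mu_N,\mu_N')\le\delta$. Let $V'\in\mathcal C_r(c')$ be its normalized potential. The measure $\sigma_N=\mu_N'*\gamma_\delta$ has potential
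$$U(x)=\frac{q(x)}\delta-\Lambda_1\Big(V'+\frac q\delta\Big)\Big(\frac x\delta\Big)+\frac m2\log\delta .$$
By Proposition 3.4, $U\in\mathcal S(c'/(1+c'\delta),1/\delta)$.

Apply Proposition 5.1 with $\eta=\delta$. Here $\ell=(c\delta)^{-1/2}$ and $w\le w_\delta+\delta$. We obtain $f\in\mathcal S(a',L)$ with $L=\ell+\delta$ and
$$0\le L\,\Gamma(f)\le(\ell+\delta)\big(\tfrac12\ell(w_\delta+\delta)^2+\delta\big).$$
The right side tends to $0$ with $\delta$, which proves (6.1).

*Step 2: convergence of the distance.* Let $C_\infty$ be the supremum of $\langle x,y\rangle$ over couplings of $\mu$ and $\nu$, and put $C_\omega=\lim_\omega C(\mu_N,\nu_N)$. Define
$$G_j(x,y)=f^j_\infty(x)+(f^j_\infty)^*(y)-\langle x,y\rangle .$$
By (3.3), $G_j\ge0$ in every algebra. By (2.1), every coupling $(x,y)$ of $\mu$ and $\nu$ satisfies
$$G_j(x,y)=\Gamma(f^j)+C_\omega-\langle x,y\rangle.\tag{6.2}$$
Letting $j\to\infty$ gives $C_\infty\le C_\omega$.

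Conversely, let $(X_N,Y_N)$ be any couplings of $\mu_N$ and $\nu_N$. Their joint noncommutative laws are random elements of a compact metrizable space, namely the embeddable laws with a fixed norm bound. Every subsequential limit distribution is carried by couplings of $\mu$ and $\nu$. Hence $\limsup\mathbb E\langle X_N,Y_N\rangle\le C_\infty$.

Thus $C_\omega=C_\infty$ for every $\omega$. Second moments converge, so $W_2(\mu_N,\nu_N)\to d(\mu,\nu)$.

If the couplings $(X_N,Y_N)$ are asymptotically optimal, then each limit distribution is carried by *optimal* couplings. In particular, optimal couplings exist, and part (3) will follow from their uniqueness.

*Step 3: uniqueness.* The estimate used here is in the spirit of the stability of Lipschitz Brenier maps [G]. For any $x,y,y',h$ in one algebra, (S2) gives
$$0\le G_j(x+h,y)+G_j(x-h,y')\le G_j(x,y)+G_j(x,y')+L_j|h|^2-\langle h,y-y'\rangle .$$
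Taking $h=(y-y')/(2L_j)$ yields
$$|y-y'|^2\le4L_j\big(G_j(x,y)+G_j(x,y')\big).\tag{6.3}$$

Let $(x,y)$ be optimal. By (6.2), $G_j(x,y)=\Gamma(f^j)$. Put $y'=E_{\mathrm W^*(x)}y$. Since $(f_\infty^j)^*$ is E-convex and $\langle x,y'\rangle=\langle x,y\rangle$, we have $G_j(x,y')\le\Gamma(f^j)$. Now (6.1) and (6.3) give $y=y'$, so $y\in\mathrm W^*(x)^m$.

Any two optimal couplings can therefore be realized as $(x,y)$ and $(x,y')$ in the same algebra $\mathrm W^*(x)$. Applying (6.1) and (6.3) again gives $y=y'$.

This proves the assertions of §6.1. Part (3) is symmetric in the two models, so it is now fully proved.

### 6.2 General convex models

Take $\nu_N^\eta$ and $T_N^\eta$ from Corollary 4.2, and let $\nu^\eta$ be the limit of $(\nu_N^\eta)$. Fix $x$ with law $\mu$. By §6.1, $(X_N,T_N^\eta(X_N))$ converges to the optimal coupling $(x,y^\eta)$ of $\mu$ and $\nu^\eta$, with $y^\eta\in\mathrm W^*(x)^m$.

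For every polynomial tuple $p$,
$$\mathbb E|T^\eta_N(X_N)-p(X_N)|^2\to|y^\eta-p(x)|^2.$$
Polynomials are dense in $L^2(\mathrm W^*(x))$, so it follows that
$$|y^\eta-y^{\eta'}|^2=\lim_N\mathbb E|T_N^\eta(X_N)-T_N^{\eta'}(X_N)|^2.$$
By (4.3), the norm-bounded family $y^\eta$ converges in $L^2$, as $\eta\to0$, to some $y\in\mathrm W^*(x)^m$. By (4.3) again, $(X_N,T_N(X_N))$ converges to $(x,y)$. In particular $y$ has law $\nu$, and $W_2(\mu_N,\nu_N)\to|x-y|$.

To see that $(x,y)$ is optimal, let $(x',y')$ be any coupling of $\mu$ and $\nu$. Apply §6.1 to the models $(\nu_N)$ and $(\nu_N^\eta)$. It gives $z\in\mathrm W^*(y')^m$ with law $\nu^\eta$ and $|y'-z|=\lim_NW_2(\nu_N,\nu_N^\eta)$. Hence
$$|x-y^\eta|\le|x'-z|\le|x'-y'|+\lim_NW_2(\nu_N,\nu_N^\eta).$$
Letting $\eta\to0$ gives $|x-y|\le|x'-y'|$. So $(x,y)$ is optimal, and part (1) holds.

The inverse $T_N^{-1}$ is the Brenier map from $\nu_N$ to $\mu_N$, and it induces the same coupling. Exchanging the two models therefore gives $x\in\mathrm W^*(y)^m$.

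Finally, $\mathbb E|T_N(X_N)-p(X_N)|^2\to|y-p(x)|^2$, which can be made arbitrarily small by the choice of $p$. The same argument applies to $T_N^{-1}$. This proves part (2). ∎

## 7. Removing the cutoff, and the proof of Corollary B

### 7.1 Strongly convex models without cutoff

Let $(\mu_N)$ be a $c$-strongly convex model with $r=\infty$. The minimizer $z_N$ of $V_N$ is scalar, by invariance. It is bounded in $N$, because the restrictions of $V_N$ to scalar tuples are $c$-strongly convex and uniformly bounded on the unit ball. Integration by parts gives $\mathbb E|X_N-z_N|^2\le m/c$. So the mean $\mathbb EX_N$, which is also scalar, is bounded.

The standard norm bound for $c$-strongly log-concave matrix models with bounded mean [J1, §2.5] now gives a constant $r_0$ such that
$$\mathbb P(\|X_N\|\ge r_0+t)\le m\,e^{-cNt^2/2}\qquad(t>0).\tag{7.1}$$
Let $\tilde\mu_N$ be $\mu_N$ conditioned on $D_{r_0+1}$. This is a $c$-strongly convex model with cutoff. Since $\mathsf H(\tilde\mu_N|\mu_N)=-N^{-2}\log\mu_N(D_{r_0+1})\to0$, Talagrand's inequality gives $W_2(\tilde\mu_N,\mu_N)\to0$. Treat $(\nu_N)$ in the same way if it has no cutoff, and otherwise put $\tilde\nu_N=\nu_N$. Part (1) of Theorem A follows.

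An asymptotically optimal sequence of couplings of $\mu_N,\nu_N$ is, by gluing, within $o(1)$ in $L^2$ of an asymptotically optimal sequence of couplings of $\tilde\mu_N,\tilde\nu_N$. At least one of these models is strongly convex. So the latter sequence converges to the unique optimal coupling $(x,y)$, for which $\mathrm W^*(x)=\mathrm W^*(y)$.

By (7.1), the original sequence has the same limit, and traces of polynomials in it are uniformly integrable. This gives parts (2) and (3), and completes the proof of Theorem A. ∎

### 7.2 Proof of Corollary B

The first assertion is Theorem A with $\mu_N=\gamma_1$.

Now let $(\nu_N)$ be $c$-strongly convex. By §7.1 we may assume that it has a cutoff. Apply Proposition 5.1 with $\mu_N=\sigma_N=\gamma_1$, so that $a=b=1$ and $w=0$. Use Theorem A, (2.1) and the statement about $P_t$ in Lemma 3.1 to pass to the limit. We obtain $f^j\in\mathcal S(a_j,L_j)$ with $L_j\to c^{-1/2}$ and
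$$\Gamma_j:=f^j_\infty(s)+(f^j_\infty)^*(y)-\langle s,y\rangle\to0 .$$

Put $\varphi_j=f^j_\infty-f_\infty^j(s)$, and let $z$ lie in any algebra containing $s$. By (3.3),
$$\varphi_j(z)\ge\langle y,z-s\rangle-\Gamma_j.$$
By (S2), $\varphi_j(z)+\varphi_j(2s-z)\le L_j|z-s|^2$. Together these give
$$-\Gamma_j\le\varphi_j(z)-\langle y,z-s\rangle\le\Gamma_j+L_j|z-s|^2 .$$
Every law is realized in such an algebra, by taking a free product with $\mathrm W^*(s)$. Hence $\varphi=\lim_{j\to\omega}\varphi_j$ is a finite tracial function on all tuples.

The function $\varphi$ is E-convex, and $c^{-1/2}q-\varphi$ is convex. Moreover
$$0\le\varphi(z)-\langle y,z-s\rangle\le c^{-1/2}|z-s|^2,$$
so $\nabla\varphi(s)=y$. This bound also shows that $\varphi$ is bounded on $L^2$-bounded sets. Being convex, it extends continuously to $L^2(M)^m_{sa}$ for every $M$. The two convexity properties then say that its gradient is $c^{-1/2}$-Lipschitz. ∎
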